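\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PaP}{$\mathcal{P}a\mathcal{P}$}
\newcommand{\FS}{Foia\c{s}--Str\u{a}til\u{a}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}

\title[A \FS{} theorem for infinite divisibility]{A \FS{} theorem for infinitely divisible processes}
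\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a covariance can force an ergodic stationary process to be
infinitely divisible without forcing it to be Gaussian. This happens for every
spectral measure of a generic infinite measure preserving transformation $T$.
For an explicit rank one transformation and a set $A$ of measure one, we find
all the nonnegative ergodic processes with covariance $\mu(A\cap T^nA)$: each
is determined by its one-dimensional distribution, and the one with Poisson
distribution is the counting process of the Poisson suspension. For a generic
$T$, we deduce that every ergodic invariant point process with a first moment
is a Poisson cluster process, and that all the ergodic self-joinings of the
suspension are Poisson joinings.
\end{abstract}

\maketitle

\section{Introduction}

By the L\'evy--Khinchin formula, an infinitely divisible law is made of a
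Gaussian part and a Poissonian part. Each of them gives a way to realize a
covariance by a stationary process.
\begin{itemize}
\item Every finite symmetric measure $\sigma$ on the circle is the spectral
measure of a real stationary Gaussian process.
\item If $T$ preserves an infinite measure $\mu$, if $\mu(A)<\infty$, and if
$N$ is a Poisson point process of intensity $\mu$, then the counting process
$(N(T^{-n}A))_{n\in\ZZ}$ is stationary, with covariance $\mu(A\cap T^nA)$.
\end{itemize}
Foia\c{s} and Str\u{a}til\u{a} \cite{FS} discovered that the first realization
can be the only centered ergodic one. This is the case when $\sigma$ is
continuous and concentrated on the union of a Kronecker set and its conjugate.
The theory of Gaussian systems with Gaussian self-joinings \cite{LPT} rests on
their theorem, which Parreau \cite{Parreau} has extended to independent Helson
sets.

Janvresse, Roy and de la Rue \cite{Sushis} found a related phenomenon on the
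Poissonian side. They assume that the Cartesian powers of $T$ have as few
invariant measures as possible (see \cite{nfc} for an example and
\cite{Danilenko} for a close notion). They prove that an ergodic invariant
point process with moments of all orders is then a superposition of shifted
Poisson processes. The result is extended to random measures in
\cite{Splittings}. These theorems assume that the process already lives on the
space where $T$ acts, and they use all its moment measures. The theorem of
Foia\c{s} and Str\u{a}til\u{a} needs nothing but a covariance.

We show here that a covariance is also enough on the Poissonian side. We
introduce a property \eqref{W} of measures on the circle, and we prove that
\emph{every ergodic stationary process whose spectral measure satisfies
\eqref{W} is infinitely divisible}. The maximal spectral type of a generic
infinite measure preserving transformation satisfies \eqref{W}, so that both
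the Gaussian and the Poissonian parts do occur. We then construct $T$ and $A$
for which \emph{the counting process $(N(T^{-n}A))$ is the only ergodic process
with Poisson one-dimensional distribution and covariance $\mu(A\cap T^nA)$}.

Three questions close \cite{Sushis}: whether moments of order two can suffice,
whether $T$ can have an uncountable centralizer, and whether it is common or
rare for all the ergodic self-joinings of a suspension to be Poisson joinings.
Our theorem answers them for the generic transformation. Its centralizer is
uncountable, a first moment forces an ergodic invariant point process to be a
Poisson cluster process, and the ergodic self-joinings of all orders of its
suspension are Poisson.

\subsubsection*{Notations}
We write $\TT$ for the unit circle, $z$ for the variable on $\TT$, and
$\widehat\sigma(n):=\int z^n\,d\sigma$. A set or a measure on $\TT$ is
\emph{symmetric} if it is invariant under conjugation. The Koopman operator of
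a transformation $S$ is denoted by $U_S$. The spectral measure $\sigma_F$ of a
square integrable function $F$ with values in $\RR^d$ is the sum of the spectral
measures of its coordinates. It is symmetric, and
$\widehat{\sigma_F}(n)=\int\langle F\circ S^n,F\rangle$. The spectral measure
of a square integrable stationary process $(Y_n)_{n\in\ZZ}$ is that of
$Y_0-\EE[Y_0]$. The cardinality of $J$ is $\#J$.

\subsection{Infinitely divisible processes}
\label{sec:ID}

A process is \emph{infinitely divisible} if all its finite-dimensional
distributions are. We refer to \cite{Sato} for infinitely divisible laws on
$\RR^d$. By a theorem of Maruyama \cite{Maruyama} (see also \cite{Roy07}), a
real stationary infinitely divisible process $Y$ has a unique \emph{L\'evy
measure}. This is a shift-invariant $\sigma$-finite measure $\nu$ on
$\RR^\ZZ\setminus\{0\}$ which projects, away from the origin, on the L\'evy
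measures of the finite-dimensional distributions. If $Y$ is nonnegative, it
has no Gaussian part, $\nu$ is concentrated on $\RR_+^\ZZ$, and there is a
\emph{drift} $b\ge0$ such that
\begin{equation}
\label{eq:Laplace}
\EE\Bigl[e^{-\sum\theta_nY_n}\Bigr]
=\exp\Bigl(-b\sum\theta_n-\int\bigl(1-e^{-\sum\theta_ny_n}\bigr)\,d\nu(y)\Bigr)
\end{equation}
for every finitely supported sequence $\theta_n\ge0$. If $Y$ is moreover square
integrable, then $\Cov(Y_0,Y_n)=\int y_0y_n\,d\nu$.

Throughout the paper, $X$ is a complete separable metric space, $\mu$ is an
infinite continuous Borel measure on $X$ which is finite on bounded sets, and
$T$ is an invertible ergodic transformation preserving $\mu$. The
\emph{Poisson suspension} $T_*$ is the action of $T$ on configurations of
points, endowed with the law of the Poisson process of intensity $\mu$. A
suspension is ergodic as soon as its base has no invariant set of finite
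positive measure (see \cite{Roy07}).

\subsection{Patterns and Property (W)}

\begin{definition}
A \emph{pattern} is a triple $\pi=(p,V,\varepsilon)$, with $V\subset\ZZ/p\ZZ$
and $\varepsilon:V\to\ZZ$, of one of the following two kinds.
\begin{itemize}
\item In a \emph{full} pattern, $p\ge1$ is odd, $V=\ZZ/p\ZZ$, and $\varepsilon$
is any function satisfying $\varepsilon(-u)=-\varepsilon(u)$.
\item In the \emph{punctured} pattern with integer parameter $\kappa\ge1$, we
have $p=9$, $V=\{\pm1,\pm2,\pm3,\pm4\}$, and
$\varepsilon(\pm i)=\pm7^{i-1}\kappa$ for $1\le i\le4$.
\end{itemize}
To a pattern $\pi$ and to $a\in\ZZ$ we associate the trigonometric polynomial
\[
q^\pi_a(z):=\frac1{\#V}\sum_{u\in V:\ u+a\in V}z^{\varepsilon(u+a)-\varepsilon(u)}.
\]
\end{definition}

One can think of a periodic row of slots in a cutting and stacking
construction. The slots indexed by $V$ receive a column, and the column in slot
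$u$ is displaced by $\varepsilon(u)$ levels. The polynomial $q_a^\pi$ describes
the effect of a jump of $a$ slots. We consider the following property of a
finite symmetric measure $\sigma$ on $\TT$:
\begin{equation}
\label{W}\tag{W}
\parbox{10.5cm}{For each pattern $\pi$, there are positive integers $(m_j)$ such
that, for every $a\in\ZZ$, $z^{am_j}\to q_a^\pi$ weakly in $L^2(\sigma)$.}
\end{equation}
Since these functions are bounded, the convergence also holds weakly in
$L^2(\tau)$ for every finite $\tau\ll\sigma$. We say that $T$ satisfies
\eqref{W} if its maximal spectral type on $L^2(\mu)$ does. This means that
$U_T^{am_j}\to q_a^\pi(U_T)$ in the weak operator topology.

\subsection{Roadmap of the paper}

Khinchin proved that a law on the line without indecomposable convolution
factor is infinitely divisible (see \cite{LO}). We follow this scheme for laws
of stationary processes. In Section~\ref{sec:splittings}, we use weak limits of
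powers to split a process into asymptotically conditionally independent
spectral pieces; the independence of spectral pieces is also the main step of
\cite{FS}. If the process is indecomposable, only one piece can be active at a
time. The index of the active piece is a random colouring of $\ZZ$, and the
probability that two sites have the same colour essentially dominates the
covariance (Proposition~\ref{prop:colouring}).

Section~\ref{sec:getting} shows that \eqref{W} rules out such colourings
(Proposition~\ref{prop:no_colouring}). The obstruction is a parity argument in
a finite graph, and it comes from the empty slot of the punctured patterns. A
gap of the same nature, between overlaps of sets and probabilities of
agreement, is known in correlated sampling \cite{sampling}. The main result,
Theorem~\ref{theo:main}, follows.

In Section~\ref{sec:rank_one} we construct an infinite rank one transformation
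satisfying \eqref{W}, and deduce that \eqref{W} is generic
(Corollary~\ref{cor:generic}). For this example, Theorem~\ref{theo:positive}
classifies the nonnegative ergodic processes with covariance $\mu(A\cap T^nA)$.

Section~\ref{sec:joinings} contains the applications to point processes
(Theorem~\ref{theo:cluster}) and to joinings (Theorem~\ref{theo:PaP}). In
Section~\ref{sec:spectral} we show that, in our example, every system
spectrally isomorphic to the suspension is generated by an infinitely divisible
process (Theorem~\ref{theo:spectral}), and we give a disjointness result.

\section{General results about splittings of stationary processes}
\label{sec:splittings}

In this section and the next one, $\sigma$ is a finite symmetric measure
satisfying \eqref{W}.

\subsection{Halving the spectrum}

\begin{lemma}
\label{lemma:halving}
The measure $\sigma$ is continuous. There are positive integers $m_j$ and
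symmetric Borel sets $E_j\subset\TT$ such that
\begin{enumerate}
\item[(i)] $z^{am_j}\to(1+z^a)/2$ weakly in $L^2(\sigma)$, for every $a\in\ZZ$;
\item[(ii)] $z^{m_j}-(z\ind{E_j}+\ind{E_j^c})\to0$ in $\sigma$-measure;
\item[(iii)] $\ind{E_j}\to1/2$ weakly in $L^2(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$, consider the full pattern with $\varepsilon(u)=u$ if $|u|\le p/4$,
and $\varepsilon(u)=0$ if $p/4<|u|<p/2$. For fixed $a$, its polynomial $q_a$
converges uniformly to $(1+z^a)/2$ as $p\to\infty$. The weak topology is
metrizable on bounded subsets of $L^2(\sigma)$, so a diagonal argument gives (i).

By (i), $\sigma$ has no atom at a point $z\ne1$, since $|1+z|<2$ there. It has
no atom at $1$ either, since $q_1^\pi(1)=7/8$ for a punctured pattern.

The function $f_z(w):=|w-1|^2|w-z|^2$ is a trigonometric polynomial in $z$ and
$w$. Hence, by (i),
\[
\int f_z(z^{m_j})\,d\sigma\longrightarrow\int\frac{f_z(1)+f_z(z)}2\,d\sigma=0 .
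\]
This gives (ii) with $E_j:=\{z:|z^{m_j}-z|<|z^{m_j}-1|\}$. From (i) and (ii) we
get $(z-1)\ind{E_j}\to(z-1)/2$ weakly, and (iii) follows because
$\sigma(\{1\})=0$.
\end{proof}

\subsection{Indecomposable laws}

Fix $d\ge1$. Let $\cS$ be the set of laws of the centered, square integrable,
stationary processes $Y$ with values in $\RR^d$ whose spectral measure is
absolutely continuous with respect to $\sigma$. The \emph{variance} of
$\lambda\in\cS$ is $v(\lambda):=\EE|Y_0|^2$. We write $\lambda_1*\lambda_2$ for
the law of the sum of two independent processes. Spectral measures and
variances add up under this operation. We will use two observations.
\begin{enumerate}
\item[(a)] If $\lambda_1$ and $\lambda_2$ are stationary, centered and square
integrable, and if $\lambda_1*\lambda_2\in\cS$, then
$\lambda_1,\lambda_2\in\cS$.
\item[(b)] If $\lambda=\lambda_1*\lambda_2$ is ergodic and
$\lambda_1,\lambda_2\in\cS$, then $\lambda$ is also the convolution of two
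\emph{ergodic} elements of $\cS$, with variances $v(\lambda_1)$ and
$v(\lambda_2)$.
\end{enumerate}
The first one is clear. For the second one, let $(\lambda_1^s)$ and
$(\lambda_2^t)$ be the ergodic components of $\lambda_1$ and $\lambda_2$.
Almost all of them are square integrable, and they are centered because
$\sigma(\{1\})=0$. The ergodic law $\lambda$ is an average of the stationary
laws $\lambda_1^s*\lambda_2^t$, so it equals almost all of them. Thus
$v(\lambda_1^s)+v(\lambda_2^t)$ is almost everywhere constant. Each of the two
terms is then constant, and we conclude by (a).

\begin{definition}
An ergodic law $\lambda\in\cS$ with $v(\lambda)>0$ is \emph{indecomposable} if
it is not the convolution of two elements of $\cS$ with positive variances.
\end{definition}

Until the end of this section, $(\Omega,\PP,S)$ is an ergodic system, and
$F:\Omega\to\RR^d$ is such that the law $\lambda$ of $(F\circ S^n)$ is an
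indecomposable element of $\cS$. We normalize by $\EE|F|^2=1$, and we write
$\|\cdot\|$ for the $L^2$ norm. For a symmetric Borel set $E\subset\TT$, the
spectral projector $P_E:=\ind{E}(U_S)$ preserves real functions. We apply it to
each coordinate.

\begin{prop}
\label{prop:one_piece}
After passing to a subsequence of $(E_j)$, there are sets $B_j\subset\Omega$
such that
\[
\PP(B_j\triangle S^{-1}B_j)\to0\qquad\text{and}\qquad
\|P_{E_j}F-\ind{B_j}F\|\to0 .
\]
\end{prop}

\begin{proof}
Set $F_j':=P_{E_j}F$ and $F_j'':=F-F_j'$. Let $\Lambda_j$ be the joint law of
the processes $(F_j'\circ S^n)_n$ and $(F_j''\circ S^n)_n$. These laws are
tight, and we may assume that they converge to the law $\Lambda$ of a
stationary pair $(Y',Y'')$. Both processes are square integrable, and
$Y:=Y'+Y''$ has law $\lambda$. By Fatou's lemma,
\begin{equation}
\label{eq:centered}
\EE\Bigl|\frac1\ell\sum_{0\le n<\ell}Y_n'\Bigr|^2
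\le\Bigl\|\frac1\ell\sum_{0\le n<\ell}F\circ S^n\Bigr\|^2
\xrightarrow[\ell\to\infty]{}0,
\end{equation}
and the same holds for $Y''$.

By Lemma~\ref{lemma:halving}~(ii), we have
$\|F_j'\circ S^{m_j}-F_j'\circ S\|\to0$ and
$\|F_j''\circ S^{m_j}-F_j''\|\to0$. Since $S^{m_j}$ preserves $\PP$, the limit
$\Lambda$ is invariant when we shift $Y'$ and leave $Y''$ fixed. It is
therefore invariant under the action of $\ZZ^2$ which shifts the two processes
separately.

Consider an ergodic component of $\Lambda$ for this action. Its marginals
$\lambda'$ and $\lambda''$ are ergodic. If we condition it on an event
concerning $Y''$, the law of $Y'$ is shift-invariant and absolutely continuous
with respect to $\lambda'$, hence equal to $\lambda'$. So the component is
$\lambda'\otimes\lambda''$. For almost every component, $\lambda'$ and
$\lambda''$ are square integrable, they are centered by \eqref{eq:centered},
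and $\lambda'*\lambda''=\lambda$ by ergodicity of $\lambda$. By (a) and
indecomposability, one of them has variance zero. We have proved that,
$\Lambda$-almost surely, one of the processes $Y'$, $Y''$ vanishes identically.

Let $O_\ell$ be the event
$\sum_{0\le n<\ell}|Y_n'|>\sum_{0\le n<\ell}|Y_n''|$, and let
$B_{j,\ell}\subset\Omega$ be the corresponding event for $F_j'$ and $F_j''$. Set
$\eta_\ell:=\lambda(Y_0=\dots=Y_{\ell-1}=0)$, which tends to $0$ since
$\lambda$ is ergodic with positive variance. Outside a set of
$\Lambda$-measure at most $2\eta_\ell$, the indicators of $O_\ell$ and of its
shift are continuous, and both are equal to the indicator of $\{Y''\equiv0\}$.
By weak convergence,
\begin{gather*}
\limsup_j\PP(B_{j,\ell}\triangle S^{-1}B_{j,\ell})\le2\eta_\ell,\\
\limsup_j\PP\bigl(|F_j'-\ind{B_{j,\ell}}F|>1/\ell\bigr)\le2\eta_\ell .
\end{gather*}
Take $B_j:=B_{j,\ell_j}$, where $\ell_j\to\infty$ slowly enough. Then
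$\PP(B_j\triangle S^{-1}B_j)\to0$, and $R_j:=F_j'-\ind{B_j}F$ tends to $0$ in
probability. As $(R_j)$ is bounded in $L^2$, we get $\EE[|R_j||F|]\to0$.
Finally, $P_{E_j}$ is an orthogonal projector, so
$\|F_j'\|^2=\EE\langle F_j',F\rangle$. Expanding the square gives
\[
\|R_j\|^2=\EE\bigl\langle R_j,(1-2\ind{B_j})F\bigr\rangle\longrightarrow0 .
\qedhere
\]
\end{proof}

\subsection{Indecomposability gives colourings}

We need a standard consequence of ergodicity. For $g\in L^1(\PP)$,
\begin{equation}
\label{eq:almost_invariant}
\int_Dg\,d\PP-\PP(D)\,\EE[g]\longrightarrow0
\quad\text{as }\PP(D\triangle S^{-1}D)\to0 .
\end{equation}
Indeed, fix an ergodic average of $g$ which is close to $\EE[g]$ in $L^1$. Its
integral over $D$ is close to that of $g$ when $D$ is sufficiently invariant.

\begin{prop}
\label{prop:colouring}
For every $\eta>0$, there is a measurable map $\chi$ from $\Omega$ to a finite
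set, which takes each value with probability at most $\eta$, and such that
\[
|\widehat{\sigma_F}(n)|\le\PP(\chi\circ S^n=\chi)+\eta
\qquad\text{for all }n\in\ZZ .
\]
\end{prop}

\begin{proof}
The sets $B_j$ are asymptotically invariant, so
$\|P_{E_j}H-\ind{B_j}H\|\to0$ for $H=F\circ S^n$. This extends to every $H$ in
the closed linear span of these functions, and in particular to $H=P_EF$.
Moreover $\|P_{E_j}F\|^2=\sigma_F(E_j)\to1/2$ by
Lemma~\ref{lemma:halving}~(iii). Applying \eqref{eq:almost_invariant} to
$g=|F|^2$, we get $\PP(B_j)\to1/2$. Applying it to indicators, we get
$\PP(B_j\cap B)\to\PP(B)/2$ for every $B$.

We claim that, for all $r\ge0$ and $\delta>0$, there are a partition
$(\Omega_i)_{1\le i\le2^r}$ of $\Omega$ and a partition $(E^i)_{1\le i\le2^r}$
of $\TT$ into symmetric sets such that, for each $i$,
\[
\PP(\Omega_i)<2^{-r}+\delta,\qquad
\PP(\Omega_i\triangle S^{-1}\Omega_i)<\delta,\qquad
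\|P_{E^i}F-\ind{\Omega_i}F\|<\delta .
\]
This is trivial for $r=0$. To pass from $r$ to $r+1$, cut each $\Omega_i$ by
$B_j$ and each $E^i$ by $E_j$, with $j$ large. The first two conditions are
then satisfied. The third one follows from
\[
\|P_{E^i\cap E_j}F-\ind{\Omega_i\cap B_j}F\|
\le\|(P_{E_j}-\ind{B_j})P_{E^i}F\|+\|P_{E^i}F-\ind{\Omega_i}F\|
\]
and from the same inequality for the complements of $E_j$ and $B_j$.

Fix $r$ with $2^{-r}\le\eta/2$, and set $\chi:=i$ on $\Omega_i$. For $n\in\ZZ$,
let $D:=\{\chi\circ S^n=\chi\}$. We have
\[
\widehat{\sigma_F}(n)=\sum_i\EE\langle(P_{E^i}F)\circ S^n,P_{E^i}F\rangle .
\]
Replacing $P_{E^i}F$ by $\ind{\Omega_i}F$ changes this sum by at most
$2^{r+1}\delta$, and turns it into $\int_D\langle F\circ S^n,F\rangle\,d\PP$.
Hence
\[
|\widehat{\sigma_F}(n)|\le2^{r+1}\delta
+\frac12\int_{S^nD}|F|^2\,d\PP+\frac12\int_D|F|^2\,d\PP .
\]
Now $\PP(D\triangle S^{-1}D)\le2\PP(\chi\circ S\ne\chi)\le2^{r+1}\delta$,
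whatever the value of $n$. We conclude by \eqref{eq:almost_invariant}, taking
$\delta$ small enough.
\end{proof}

\section{Getting infinite divisibility}
\label{sec:getting}

\subsection{A finite graph}
\label{sec:graph}

Set $M:=7^4$ and $G:=\ZZ/9\ZZ\times\ZZ/M\ZZ$. Let $(e_i)$ be the canonical
basis of $\ZZ^4$, and let $\varphi:\ZZ^4\to G$ be the homomorphism defined by
$\varphi(e_i):=(i,7^{i-1})$. Reading the second coordinate in base $7$, we see
that
\begin{equation}
\label{eq:injective}
\varphi(x)=0\text{ and }\|x\|_\infty\le6\quad\Longrightarrow\quad x=0 .
\end{equation}
We set
\[
\cE:=\{\pm e_1,\dots,\pm e_4\},\qquad
\cR:=\{s+t:\ s,t\in\cE,\ t\ne-s\},\qquad\Delta:=\varphi(\cR).
\]
We call $s$ and $t$ the \emph{symbols} of $s+t\in\cR$; they may be equal. Two
points of $G$ are \emph{adjacent} if their difference belongs to $\Delta$.

\begin{lemma}
\label{lemma:nine}
Among any nine points of $G$, at least five pairs are not adjacent.
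\end{lemma}

\begin{proof}
Assume that at most four pairs are not adjacent. One of the nine points is then
adjacent to all the others, and we may assume that it is $0$. The others are
the images of eight distinct elements of $\cR$.

If $\alpha,\alpha'\in\cR$ have adjacent images, then $\alpha-\alpha'\in\cR$ by
\eqref{eq:injective}. In this case they have a common symbol, since otherwise
$\|\alpha-\alpha'\|_1=4$.

Let $s$ be a symbol which occurs in the largest number $k$ of our eight
elements. Only seven elements of $\cR$ contain $s$, so $k\le7$. An element
which does not contain $s$ shares a symbol with at most two of those which do.
If $k\ge3$, this gives at least $(8-k)(k-2)\ge5$ non-adjacent pairs. If
$k\le2$, each of the eight elements shares a symbol with at most two of the
others, and there are at least $20$ non-adjacent pairs. Both cases contradict
the assumption.
\end{proof}

\begin{lemma}
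\label{lemma:parity}
Colour $G$ so that two distinct points with the same first coordinate never
have the same colour. Then there are at most $7\#G-1$ ordered pairs of adjacent
points with the same colour.
\end{lemma}

\begin{proof}
A colour class $K$ has at most nine points. If $\#K=8$, it contains at most
$7\#K$ ordered adjacent pairs. If $1\le\#K\le7$, it contains fewer than $7\#K$
of them. The same is true if $\#K=9$, since Lemma~\ref{lemma:nine} leaves at
most $62$. As $\#G$ is odd, some class does not have eight points.
\end{proof}

\subsection{Property (W) excludes colourings}

\begin{prop}
\label{prop:no_colouring}
Let $\tau$ be a symmetric probability measure satisfying \eqref{W}. If $\eta>0$
is small enough, there is no finite-valued ergodic stationary process
$(\chi_n)$ such that $\chi_0$ takes each value with probability at most $\eta$,
and
\begin{equation}
\label{eq:domination}
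|\widehat\tau(n)|\le\gamma(n)+\eta\quad\text{for all }n\in\ZZ,
\qquad\text{where }\gamma(n):=\PP(\chi_n=\chi_0).
\end{equation}
\end{prop}

\begin{proof}
Assume that such a process exists. We will extract from it a random colouring
of $G$ which contradicts Lemma~\ref{lemma:parity}. The constants in the
$O(\eta)$ below are absolute.

\medskip\noindent
\emph{First step: a progression with distinct colours.} By ergodicity,
\[
\lim_{\ell\to\infty}\frac1\ell\sum_{n=1}^\ell\gamma(n)
=\sum_i\PP(\chi_0=i)^2\le\eta .
\]
As $\gamma\ge0$, the upper limit of $\frac1\ell\sum_{k=1}^\ell\gamma(ak)$ is at
most $a\eta$ for each $a\ge1$. Summing over $1\le a\le M$, we find $k\ge1$ such
that
\begin{equation}
\label{eq:step1}
\gamma(ak)=O(\eta)\quad\text{and hence}\quad\widehat\tau(ak)=O(\eta)
\qquad(0<|a|\le M).
\end{equation}

\medskip\noindent
\emph{Second step: closing the progression into a cycle.} Consider the full
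pattern with $p=M$ and $\varepsilon(u)=ku$ for $|u|<M/2$. Its polynomials are
$q_M=1$ and
\[
q_a=\Bigl(1-\frac aM\Bigr)z^{ak}+\frac aM\,z^{(a-M)k}\qquad(0<a<M).
\]
By \eqref{W} and \eqref{eq:step1}, there is $\kappa\ge1$ such that
$\widehat\tau(M\kappa)\ge1-\eta$ and, for $0<a<M$,
\[
\widehat\tau(a\kappa-ak)=1-\frac aM+O(\eta),\qquad
\widehat\tau\bigl(a\kappa-(a-M)k\bigr)=\frac aM+O(\eta).
\]
By \eqref{eq:domination}, the probabilities of the events
$\{\chi_{a\kappa}=\chi_{ak}\}$ and $\{\chi_{a\kappa}=\chi_{(a-M)k}\}$ add up to
at least $1-O(\eta)$. Their intersection has probability at most
$\gamma(Mk)=O(\eta)$, so one of them occurs with probability $1-O(\eta)$. By
\eqref{eq:step1}, both $\chi_{ak}$ and $\chi_{(a-M)k}$ differ from $\chi_0$
with probability $1-O(\eta)$. Therefore
\begin{equation}
\label{eq:step2}
\gamma(M\kappa)=1-O(\eta),\qquad
\gamma(a\kappa)+|\widehat\tau(a\kappa)|=O(\eta)\quad(0<|a|<M).
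\end{equation}

\medskip\noindent
\emph{Third step: a colouring of $G$.} Now take the punctured pattern with this
parameter $\kappa$, and write its polynomials as
$q_a=\sum_bw(a,b)z^{b\kappa}$. Here $|b|\le2\cdot7^3<M/2$. The pairs $(a,b)$
with $1\le a\le8$ and $w(a,b)>0$ represent each element of $\Delta$ exactly
once, and
\[
\sum_{a=1}^8\sum_bw(a,b)=\frac{8\cdot7}{8}=7,\qquad w(9,0)=1 .
\]
For $|b|<M/2$, \eqref{eq:step2} gives
$\int z^{-b\kappa}q_a\,d\tau=w(a,b)+O(\eta)$. By \eqref{W} and
\eqref{eq:domination}, we find $m$ such that
\begin{equation}
\label{eq:step3}
\gamma(am-b\kappa)\ge w(a,b)-O(\eta)\qquad(1\le a\le9,\ |b|<M/2).
\end{equation}

Give the colour $\chi_{am-b\kappa}$ to the point $(a,b)$ of $G$, where
$0\le a<9$ and $0\le b<M$. Both $\gamma(9m)$ and $\gamma(M\kappa)$ are
$1-O(\eta)$. So changing $a$ by $9$, or $b$ by $M$, modifies
$\chi_{am-b\kappa}$ with probability $O(\eta)$ only. By \eqref{eq:step3} and
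stationarity, for $x\in G$ and $(a,b)$ representing an element of $\Delta$ as
above, the points $x$ and $x+(a,b)$ have the same colour with probability at
least $w(a,b)-O(\eta)$. The expected number of ordered pairs of adjacent points
with the same colour is thus at least $7\#G-O(\eta)$.

On the other hand, by \eqref{eq:step2}, the colouring satisfies the hypothesis
of Lemma~\ref{lemma:parity} with probability $1-O(\eta)$. The same expectation
is therefore at most $7\#G-1+O(\eta)$. This is impossible for small $\eta$.
\end{proof}

\subsection{Decomposability implies infinite divisibility}

\begin{theo}
\label{theo:main}
Let $\sigma$ satisfy \eqref{W}. Let $Y$ be an ergodic, square integrable,
stationary process with values in $\RR^d$, whose spectral measure is absolutely
continuous with respect to $\sigma$. Then $Y$ is infinitely divisible.
\end{theo}

\begin{proof}
By Propositions~\ref{prop:colouring} and~\ref{prop:no_colouring}, $\cS$ has no
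indecomposable element. By (b), every ergodic element of $\cS$ with positive
variance is then the convolution of two such elements. Splitting repeatedly the
factor with the smaller variance, we see that it has factors in $\cS$ with
arbitrarily small positive variance.

Let $\lambda\in\cS$ be ergodic, and consider the pairs
$(\lambda_1,\lambda_2)\in\cS^2$ with $\lambda_1*\lambda_2=\lambda$. Their
variances are bounded, so they form a tight family. A weak limit of such pairs
consists of stationary, centered, square integrable laws whose convolution is
$\lambda$. By (a), the set of these pairs is therefore compact. On this set,
$v(\lambda_1)$ and $v(\lambda_2)$ are lower semicontinuous and have constant
sum, so they are continuous.

Choose a pair which minimizes $|v(\lambda_1)-v(\lambda_2)|$. By (b), we can
take both laws ergodic. Suppose that $v(\lambda_1)>v(\lambda_2)$. We can write
$\lambda_1=\lambda_3*\lambda_4$ with
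$0<v(\lambda_4)<v(\lambda_1)-v(\lambda_2)$, and the pair
$(\lambda_3,\lambda_4*\lambda_2)$ contradicts minimality. Hence
$v(\lambda_1)=v(\lambda_2)=v(\lambda)/2$.

By induction, for each $r$, the law of $Y-\EE[Y_0]$ is a convolution of $2^r$
centered stationary laws, each carrying a fraction $2^{-r}$ of its variance.
Every finite-dimensional distribution of this process is thus the law of the
row sums of a null array. It is infinitely divisible by Khinchin's theorem on
null arrays \cite[Theorem~9.3]{Sato}.
\end{proof}

In particular, no nonconstant bounded ergodic process has a spectral measure
satisfying \eqref{W}, since a bounded infinitely divisible variable is constant.

\section{A covariance which determines the counting process}
\label{sec:rank_one}

\subsection{Tight sets}

For a finite subset $C$ of an Abelian group, we set
$c_C(v):=\#\{x\in C:x+v\in C\}/\#C$.

\begin{definition}
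The set $C$ is \emph{tight} if every set $K$ with $K-K\subset C-C$ satisfies
$\#K\le\#C$, with equality only when $K$ is a translate of $C$.
\end{definition}

Let $\pi=(p,V,\varepsilon)$ be a pattern, let $t\ge2$ be an integer, and set
$R:=pt-1$. We view $\varepsilon$ as a $p$-periodic function, and we define
\[
\Gamma(\pi,t):=\{(a,\varepsilon(a)):\ |a|\le R,\ a\bmod p\in V\}\subset\ZZ^2,
\]
with one modification: if $\pi$ is full, we replace the two extreme points by
$\pm(R,L)$, where $L:=2\max|\varepsilon|+1$. We call the second coordinate of a
point its \emph{label}. The labels are bounded independently of $t$, and
\begin{equation}
\label{eq:coefficients}
\sum_kc_{\Gamma(\pi,t)}(a,k)\,z^k\xrightarrow[t\to\infty]{}q_a^\pi(z)
\qquad(a\in\ZZ).
\end{equation}

\begin{lemma}
\label{lemma:tight}
The set $\Gamma=\Gamma(\pi,t)$ is tight in $\ZZ^2$.
\end{lemma}

\begin{proof}
Assume that $K-K\subset\Gamma-\Gamma$. The first coordinates of the points of
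$K$ are distinct, and after a translation they lie in $[-R,R]$. If both $R$ and
$-R$ occur, we can also assume that $K$ contains the two extreme points of
$\Gamma$, since only one element of $\Gamma-\Gamma$ has first coordinate $2R$.

Suppose that $\pi$ is full. Then $\#K\le2R+1=\#\Gamma$. In case of equality,
let $(a,k)\in K$ with $|a|<R$. An element of $\Gamma-\Gamma$ with first
coordinate $R-a$ has label $L-\varepsilon(a)$ if it involves an extreme point,
because $\varepsilon$ is odd. Otherwise its label has absolute value less than
$L$. So $k=\varepsilon(a)$ or $|k-L|<L$. In the same way, the other extreme
point gives $k=\varepsilon(a)$ or $|k+L|<L$. Hence $k=\varepsilon(a)$, and
$K=\Gamma$.

Suppose now that $\pi$ is punctured. Differences of labels are multiples of
$\kappa$, so we may assume that $\kappa=1$. Two points of $K$ whose first
coordinates are congruent modulo $9$ have the same label. Any two other points
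of $K$ have adjacent images in $G$. By Lemma~\ref{lemma:nine}, the first
coordinates miss some residue modulo $9$. In $[-R,R]$, the residue $0$ occurs
$2t-1$ times, and each other residue occurs $2t$ times. So
$\#K\le16t=\#\Gamma$, and in case of equality $K$ and $\Gamma$ have the same
first coordinates.

In that case $K$ contains $\pm(R,-1)$, whose images in $G$ are
$\mp\varphi(e_1)$. This settles the points $(a,k)\in K$ with $a\equiv\pm1$
modulo $9$. The image of any other point $(a,k)\in K$ can be written
$\varphi(e_1+\alpha)=\varphi(-e_1+\alpha')$, with $\alpha,\alpha'\in\cR$. By
\eqref{eq:injective}, $\alpha'=\alpha+2e_1$. This forces $-e_1$ to be a symbol
of $\alpha$, so that $e_1+\alpha\in\cE$. Thus $k\equiv\varepsilon(a)$ modulo
$M$. As $|k|\le2\cdot7^3+1$, we get $k=\varepsilon(a)$, and again $K=\Gamma$.
\end{proof}

\subsection{Construction of the transformation}
\label{sec:construction}

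Let $(\pi_n)_{n\ge0}$ be a sequence in which every pattern occurs infinitely
often. Set $\Gamma_n:=\Gamma(\pi_n,n+2)$, and let $L_n$ be the largest absolute
value of its labels. Starting from $h_0:=1$, we define
\begin{gather*}
H_n:=h_n+6L_n,\qquad C_n:=\{aH_n-k:\ (a,k)\in\Gamma_n\},\\
h_{n+1}:=10\,(h_n+\diam C_n).
\end{gather*}
Distinct points of $C_n$ are at distance at least $h_n$. The map
$(a,k)\mapsto aH_n-k$ does not vanish on any nonzero vector with $|k|\le6L_n$.
So a set $K\ni0$ with $K-K\subset C_n-C_n$ lifts to a subset of $\ZZ^2$ whose
differences lie in $\Gamma_n-\Gamma_n$. By Lemma~\ref{lemma:tight}, $C_n$ is
tight in $\ZZ$.

We construct $T$ on $\RR_+$ by cutting and stacking. Tower $0$ is the interval
$A:=[0,1)$. To get tower $n+1$, of height $h_{n+1}$, we cut tower $n$ into
$\#C_n$ equal columns. We put their bases at the heights $w-\min C_n$,
$w\in C_n$, and we fill the remaining levels with spacers. Since
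$h_{n+1}\ge10\,h_n\#C_n$, we obtain an ergodic rank one transformation
preserving an infinite measure $\mu$.

Let $A_n$ be the base of tower $n$, and set
\[
c_n(v):=\frac{\mu(A_n\cap T^vA_n)}{\mu(A_n)},\qquad
c(v):=c_0(v)=\mu(A\cap T^vA).
\]
By construction,
\begin{equation}
\label{eq:cn}
c_n=c_{C_n}*c_{n+1},\qquad c_n(0)=1,\qquad c_n(v)=0\quad(0<|v|<h_n).
\end{equation}
The sum $D_n:=C_0+\dots+C_{n-1}$ is direct, and its diameter $d_n$ is less than
$h_n/10$. We have $c=c_{D_n}*c_n$, and hence $c(v)=c_{D_n}(v)$ for
$|v|<h_n-d_n$.

\begin{prop}
\label{prop:example}
This transformation has simple spectrum, and it satisfies \eqref{W}.
\end{prop}

\begin{proof}
The function $\ind{A}$ is the image of $\ind{A_n}$ by a nonzero trigonometric
polynomial in $U_T$. Since $T$ is ergodic and $\mu$ is infinite, $U_T$ has no
eigenvector in $L^2(\mu)$. So $\ind{A_n}$ belongs to the cyclic space of
$\ind{A}$ for every $n$, and $\ind{A}$ is cyclic. The measure $\sigma$ with
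$\widehat\sigma=c$ thus represents the maximal spectral type of $T$.

Fix a pattern $\pi$ and integers $a,l$. For large $n$ with $\pi_n=\pi$,
\[
c(aH_n+l)=c_{D_{n+1}}(aH_n+l)
=\sum_{a',k}c_{\Gamma_n}(a',k)\,c_{D_n}\bigl((a-a')H_n+k+l\bigr).
\]
Here $|k|\le2L_n$, and $L_n$ depends only on $\pi$. The terms with $a'\ne a$
vanish as soon as $h_n-|l|>d_n$. The other ones add up to
$\sum_kc_{\Gamma_n}(a,k)\,c(k+l)$ for large $n$. By \eqref{eq:coefficients},
$\int z^lz^{aH_n}\,d\sigma\to\int z^lq_a^\pi\,d\sigma$ along these values of
$n$. This proves \eqref{W}.
\end{proof}

Let $\Aut(X,\mu)$ be the group of invertible measure preserving
transformations. It is a Polish group for the weak operator topology.

\begin{corollary}
\label{cor:generic}
The ergodic transformations satisfying \eqref{W} form a dense $G_\delta$ subset
of $\Aut(X,\mu)$.
\end{corollary}

\begin{proof}
Let $(f_i)$ be a dense sequence in $L^2(\mu)$. Property \eqref{W} says that,
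for each of the countably many patterns $\pi$ and each $r\ge1$, there is
$m\ge1$ such that
\[
\bigl|\bigl\langle(U_T^{am}-q_a^\pi(U_T))f_i,f_{i'}\bigr\rangle\bigr|<1/r
\qquad(|a|,i,i'\le r).
\]
This is a $G_\delta$ condition, and it is invariant under conjugation. The
ergodic transformations form a $G_\delta$ set, and each of them has a dense
conjugacy class \cite{Sachdeva,CK}. We conclude by
Proposition~\ref{prop:example}.
\end{proof}

\subsection{Positivity implies uniqueness}

The next lemma recovers one stage of the construction from the covariance.

\begin{lemma}
\label{lemma:peeling}
Let $C\subset\ZZ$ be tight, with diameter $d\ge1$. Let $c':\ZZ\to\RR_+$ satisfy
$c'(0)=1$ and $c'(v)=0$ for $0<|v|\le3d$. Let $\nu$ be a shift-invariant
measure on $\RR_+^\ZZ$ such that, for some $\alpha>0$,
\[
\int y_0y_v\,d\nu=\alpha\,(c_C*c')(v)\qquad(v\in\ZZ).
\]
Then there is a measurable map $y\mapsto y'\in\RR_+^\ZZ$, commuting with the
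shift, such that $y=\ind{C}*y'$ almost everywhere and
$\int y_0'y_v'\,d\nu=\alpha\,c'(v)/\#C$ for all $v$.
\end{lemma}

\begin{proof}
On $[-2d,2d]$ we have $c_C*c'=c_C$. So, for almost every $y$, two points of the
support of $y$ at distance at most $2d$ have their difference in $C-C$, and are
in fact at distance at most $d$. Being at distance at most $2d$ is therefore an
equivalence relation on the support. Each class $K$ satisfies $K-K\subset C-C$.

When $y_0>0$, let $K(y)$ be the class of $0$. We use shift invariance, and then
the identities $\sum_vc_C(v)=\#C$ and $\int y_0^2\,d\nu=\alpha$, to get
\begin{align*}
\sum_{|v|\le d}\int_{\{y_0>0,\ y_v>0\}}(y_0-y_v)^2\,d\nu
&=2\int\#K(y)\,y_0^2\,d\nu-2\sum_{|v|\le d}\int y_0y_v\,d\nu\\
&=2\int\bigl(\#K(y)-\#C\bigr)\,y_0^2\,d\nu .
\end{align*}
The left-hand side is nonnegative, and the last integrand is nonpositive by
tightness. So both sides vanish. For almost every $y$, each class is then a
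translate of $C$ on which $y$ is constant. Let $y_s'$ be this constant if $s+C$
is a class, and let $y_s':=0$ otherwise. We have $y=\ind{C}*y'$.

Set $r(v):=\#C\int y_0'y_v'\,d\nu$. Then $c_C*r=\alpha\,c_C*c'$. Moreover
$r(v)=0$ for $0<|v|\le2d$, since distinct classes are more than $2d$ apart.
Evaluating at $0$ gives $r(0)=\alpha$. The sequence $r-\alpha c'$ thus vanishes
on $[-2d,2d]$, and it satisfies the linear recurrence $c_C*(r-\alpha c')=0$, of
order $2d$. So it vanishes identically.
\end{proof}

\begin{theo}
\label{theo:positive}
Let $T$ and $A$ be as in Section~\ref{sec:construction}. Up to equality in law,
the nonnegative ergodic stationary processes with covariance $\mu(A\cap T^nA)$
are exactly the processes
\begin{equation}
\label{eq:model}
Y_n=b+\sum_{(x,t)\in\mathcal N}t\,\ind{A}(T^nx),
\end{equation}
where $b\ge0$, where $\rho$ is a measure on $(0,\infty)$ with
$\int t\,d\rho<\infty$ and $\int t^2\,d\rho=1$, and where $\mathcal N$ is a
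Poisson process of intensity $\mu\otimes\rho$.

In particular, such a process is determined by the law of $Y_0$. If $Y_0$ has a
Poisson distribution, then $Y$ has the law of $(N(T^{-n}A))_{n\in\ZZ}$, where
$N$ is the Poisson process of intensity $\mu$.
\end{theo}

\begin{proof}
The process \eqref{eq:model} has covariance $c$. It is ergodic, because
$T\times\Id$ has no invariant set of finite positive measure. The law of $Y_0$
has drift $b$ and L\'evy measure $\rho$.

Conversely, let $Y$ be nonnegative and ergodic, with covariance $c$. It is
infinitely divisible by Theorem~\ref{theo:main} and
Proposition~\ref{prop:example}. Let $b$ and $\nu$ be as in \eqref{eq:Laplace},
so that $\int y_0y_v\,d\nu=c(v)$. Let $\rho$ be the L\'evy measure of $Y_0$,
that is, the image of $\nu|_{\{y_0>0\}}$ under $y\mapsto y_0$. It satisfies the
conditions of the statement. It remains to show that $\rho$ determines $\nu$.

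We apply Lemma~\ref{lemma:peeling} inductively, using \eqref{eq:cn}. For each
$n$, we get $y=\ind{D_n}*y^{(n)}$ almost everywhere, where $y\mapsto y^{(n)}$
commutes with the shift and
\[
\int y_0^{(n)}y_v^{(n)}\,d\nu=\frac{c_n(v)}{\#D_n}.
\]
Distinct points of the support of $y^{(n)}$ are thus at distance at least
$h_n$. It follows that the sets $\{y^{(n)}_{-u}>0\}$, $u\in D_n$, form a
partition of $\{y_0>0\}$. On the set of index $u$, we have
\[
y_v=y^{(n)}_{-u}\,\ind{D_n}(u+v)\qquad(|v|\le d_n).
\]
By shift invariance, the distribution of $y^{(n)}_{-u}$ on $(0,\infty)$ does
not depend on $u$, so it is $\rho/\#D_n$. Hence $\rho$ determines the
distribution of $(y_v)_{|v|\le d_n}$ under $\nu|_{\{y_0>0\}}$. As
$d_n\to\infty$, it determines $\nu|_{\{y_0>0\}}$, and then $\nu$ by shift
invariance.

Finally, a Poisson law of variance one corresponds to $b=0$ and $\rho=\delta_1$.
\end{proof}

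\section{Application to point processes and Poisson joinings}
\label{sec:joinings}

\subsection{Point processes with a first moment}

As in \cite{Sushis}, an \emph{integrable $T$-point process} is a simple,
boundedly finite point process $N$ on $X$ whose law is invariant under $T_*$,
and whose intensity is $\alpha\mu$ for some $\alpha>0$.

We say that a random vector is \emph{Poisson-divisible} if it is compound
Poisson with jumps in $\ZZ_+^s$. This property is preserved under convergence
in law. We use the classical description of infinitely divisible point
processes \cite[Section~10.2]{DVJ}. Suppose that the vectors
$(N(B_1),\dots,N(B_s))$ are Poisson-divisible for all disjoint bounded sets
$B_k$. Then there is a unique $\sigma$-finite measure $Q$ on nonempty
configurations such that $N$ has the law of the sum of the atoms of a Poisson
process of intensity $Q$. These atoms are the \emph{clusters}, and we call $N$
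a \emph{Poisson cluster process}. Clusters may be infinite. We have
\begin{equation}
\label{eq:clusters}
\EE[N(B)]=\int\xi(B)\,dQ(\xi),\qquad\Var N(B)=\int\xi(B)^2\,dQ(\xi).
\end{equation}

\begin{theo}
\label{theo:cluster}
Assume that $T$ satisfies \eqref{W}. Then every ergodic integrable $T$-point
process $N$ is a Poisson cluster process, whose cluster measure $Q$ is
invariant under $T_*$. If moreover $\Var N(B)\le\EE[N(B)]$ for all bounded $B$,
then $N$ is a Poisson process.
\end{theo}

\begin{proof}
Give independent fair signs to the points of $N$, and let $N^\pm$ be the
resulting signed measure. For sets of finite measure, $N^\pm(B)$ is centered
and
\begin{equation}
\label{eq:signs}
\EE\bigl[N^\pm(B)\,N^\pm(B')\bigr]=\EE[N(B\cap B')]=\alpha\mu(B\cap B').
\end{equation}

Let us check that $N^\pm$ is ergodic. Let $\Phi$ and $\Psi$ be bounded
functions of its restriction to a set $B$ of finite measure. Given $N$, the
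variables $\Phi$ and $\Psi\circ T_*^n$ are independent unless
$N(B\cap T^{-n}B)>0$. This event has probability at most
$\alpha\mu(B\cap T^{-n}B)$, which tends to $0$ in Ces\`aro mean. By ergodicity
of $N$, the Ces\`aro limit of $\EE[\Phi\cdot\Psi\circ T_*^n]$ is therefore
$\EE[\Phi]\,\EE[\Psi]$.

Let $B_1,\dots,B_s$ be disjoint bounded sets, and let $(J_i)$ be a finite
partition of their union which refines them. Set $W_i:=N^\pm(J_i)$. By
\eqref{eq:signs}, the spectral measure of $W=(W_i)$ is absolutely continuous
with respect to the spectral type of $T$. By Theorem~\ref{theo:main}, $W$ is
infinitely divisible. Since it is symmetric and has integer coordinates, it is
compound Poisson, with integer jumps $w^{(1)},w^{(2)},\dots$. The vector with
coordinates
\[
V_k:=\sum_l\ \sum_{i:\,J_i\subset B_k}|w_i^{(l)}|\qquad(1\le k\le s)
\]
is Poisson-divisible.

The number of jumps with $w_i^{(l)}\ne0$ is a Poisson variable, whose parameter
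is at most $\EE[W_i^2]=\alpha\mu(J_i)$. So, outside an event of probability at
most $\alpha^2\sum_i\mu(J_i)^2$, we have $V_k=\sum_{J_i\subset B_k}|W_i|$ for
all $k$. This sum equals $N(B_k)$ if no $J_i$ contains two points of $N$. Now
take finer and finer partitions, which separate points and satisfy
$\max_i\mu(J_i)\to0$. As $N$ is simple, $(V_k)$ converges in law to $(N(B_k))$.
Hence $N$ is a Poisson cluster process.

By \eqref{eq:clusters}, $T_*\xi$ is boundedly finite for $Q$-almost every
$\xi$, and the invariance of $Q$ follows from its uniqueness. If the variance
is at most the mean, \eqref{eq:clusters} gives $\xi(B)\le1$ almost everywhere
for each bounded $B$. The clusters are then single points.
\end{proof}

\subsection{The \PaP\ property}

Let $(N_i)_{i\in I}$ be a joining of finitely or countably many Poisson
suspensions over $T$, with intensities $\alpha_i\mu$. It is a \emph{Poisson
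joining} \cite{Sushis} if it has the law of
$((\pi_i)_*(\mathcal N|_{Z_i}))_{i\in I}$, where $\mathcal N$ is the Poisson
process over some $\sigma$-finite system $(Z,Q,R)$, the sets $Z_i\subset Z$ are
invariant, and $\pi_i:Z_i\to X$ is an equivariant map sending $Q|_{Z_i}$ to
$\alpha_i\mu$. A suspension is \PaP$(\infty)$ if all its finite or countable
ergodic self-joinings are Poisson joinings.

\begin{theo}
\label{theo:PaP}
Assume that $T$ satisfies \eqref{W}. Then every ergodic joining of finitely or
countably many Poisson suspensions over $T$, with intensities $\alpha_i\mu$, is
a Poisson joining. In particular, the suspension of a generic element of
$\Aut(X,\mu)$ is \PaP$(\infty)$.
\end{theo}

\begin{proof}
The spectral measure of $N_i(B)-\alpha_i\mu(B)$ is $\alpha_i$ times that of
$\ind{B}$. By Theorem~\ref{theo:main}, any finite family of variables $N_i(B)$
is infinitely divisible. Its coordinates have Poisson laws, so it has no
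Gaussian part and no drift, and its jumps have coordinates in $\{0,1\}$. It is
therefore Poisson-divisible.

Consider $\sum_iN_i\otimes\delta_i$ as a point process on $X\times I$, where
$I\subset\ZZ$. We have just seen that it is a Poisson cluster process. Let
$(Z,Q)$ be its space of clusters, on which $R:=(T\times\Id)_*$ preserves $Q$.
By \eqref{eq:clusters}, almost every cluster has at most one point in each
$X\times\{i\}$. We take for $Z_i$ the set of clusters having such a point, and
for $\pi_i$ the position of this point. The last assertion follows from
Corollary~\ref{cor:generic}.
\end{proof}

The full pattern with $p=1$ shows that a transformation satisfying \eqref{W} is
rigid. The closure of its powers is then a non-discrete Polish group, so its
centralizer is uncountable.

\section{Spectral and disjointness results}
\label{sec:spectral}

Theorem~\ref{theo:main} allows one to detect infinite divisibility from the
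Koopman operator. The first part of the next proof is the method of polynomial
weak limits, due to Ageev and Ryzhikov (see \cite{Ryzhikov}).

\begin{theo}
\label{theo:spectral}
Assume that $T$ satisfies \eqref{W} and has simple spectrum. Then $T_*$ has
simple spectrum, and every probability preserving system which is spectrally
isomorphic to $T_*$ is generated by a real stationary infinitely divisible
process.
\end{theo}

\begin{proof}
Let $\sigma$ be a symmetric measure representing the spectral type of $T$. In
the Fock space description (see \cite[Section~4.1]{Sushis}), $U_{T_*}$ is the
multiplication by $z_1\cdots z_k$ on
$\bigoplus_{k\ge0}L^2_{\mathrm{sym}}(\TT^k,\sigma^{\otimes k})$. By
Lemma~\ref{lemma:halving}~(i), the von Neumann algebra that it generates
contains the multiplications by $\prod_i\frac{1+z_i^a}2$, for $a\in\ZZ$.

These numbers are the Fourier coefficients of the uniform measure on the $2^k$
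products $\prod_{i\in J}z_i$. As $\sigma$ is continuous, the $z_i$ are almost
surely multiplicatively independent. The products then generate a free Abelian
group of rank $k$, in which they are the vertices of a parallelepiped. The
$z_i$ are the neighbours of the vertex $1$. So our countably many functions
determine $k$ and $\{z_1,\dots,z_k\}$ on a set of full measure. The algebra is
therefore maximal Abelian, and the spectrum is simple.

Let $S$ be spectrally isomorphic to $T_*$. It is ergodic, and there is a real
function $F$ whose spectral measure is equivalent to $\sigma$. The process
$(F\circ S^n)$ is infinitely divisible by Theorem~\ref{theo:main}. Let $\nu$ be
its L\'evy measure, and let $\sigma_0$ be the spectral measure of its Gaussian
part. For real $\theta$, let $\tau_\theta$ be the sum of $\theta^2\sigma_0$ and
of the spectral measure of $e^{i\theta y_0}-1$ in $L^2(\nu)$. The
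L\'evy--Khinchin formula gives
\[
\EE\bigl[e^{i\theta F\circ S^n}e^{-i\theta F}\bigr]
=\bigl|\EE[e^{i\theta F}]\bigr|^2\exp\widehat{\tau_\theta}(n).
\]
So the spectral measure of $e^{i\theta F}$ is a positive multiple of
$\sum_{k\ge0}\tau_\theta^{*k}/k!$. As $\theta\to0$, the measure
$\theta^{-2}\tau_\theta$ converges in norm to $\sigma_F$. Hence the spectral
type of the factor generated by $F$ dominates every $\sigma^{*k}$, and it is
the maximal spectral type of $S$. Since the spectrum is simple, this factor is
the whole system.
\end{proof}

\begin{prop}
Assume that $T$ satisfies \eqref{W}. If an ergodic system $S$ is not disjoint
from $T_*$, then it has a nontrivial factor generated by an infinitely
divisible process.
\end{prop}

\begin{proof}
Take a joining of $S$ and $T_*$ which is not the product, and let $\mathcal B$
be the $\sigma$-algebra of $S$. Let $N_1$ and $N_2$ be two copies of the
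Poisson process which are conditionally independent given $\mathcal B$. They
are not independent. So the ergodic components of $(N_1,N_2)$ differ from the
product joining with positive probability.

By Theorem~\ref{theo:PaP}, these components are Poisson joinings. In such a
joining,
$\Cov(N_1(B),N_2(B))=Q(\pi_1^{-1}B\cap\pi_2^{-1}B)\ge0$, and this is positive
for large bounded $B$ unless the joining is the product. Averaging, we find $B$
such that $\Cov(N_1(B),N_2(B))>0$. This covariance is the variance of
$F:=\EE[N_1(B)\,|\,\mathcal B]-\mu(B)$. The spectral measure of $F$ is at most
that of $\ind{B}$, so Theorem~\ref{theo:main} applies to $(F\circ S^n)$.
\end{proof}

\section{Conclusion}

Property \eqref{W} implies rigidity. Our results therefore do not apply to the
transformations considered in \cite{Sushis}, whose centralizer is trivial, nor
to mixing ones. Can a covariance which tends to zero force infinite
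divisibility, and still allow a Poissonian part?

Theorem~\ref{theo:positive} uses positivity to identify the L\'evy measure. For
real processes with the same covariance, we have proved only infinite
divisibility. A description of their L\'evy measures would turn
Theorem~\ref{theo:spectral} into a complete list of the systems which are
spectrally isomorphic to our Poisson suspension.

\end{document}
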